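# Torsion cohomology of arithmetic ball quotients in low degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rapoport–Zink, Rogawski and Clozel showed that congruence ball quotients attached to sufficiently ramified central simple algebras have only trivial rational cohomology in low degrees. We prove a counterpart for torsion coefficients. Under a ramification hypothesis at one prime $p_0$, almost every local factor of the adelic group acts trivially on the mod $\ell$ cohomology of the whole congruence tower, for every $\ell\ne p_0$, in an explicit range of degrees. In every odd dimension $n\ge3$ there are examples where the range is $j<(n+1)/2$, although the real rank is one. In this range the mod $\ell$ Betti numbers of principal congruence covers, of level prime to a fixed ideal, are bounded by a power of the logarithm of the volume. The proof compares the ball quotient with unitary Shimura varieties of higher rank, using their $p$-adic geometry at several primes.

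**Contents.** 1. Introduction. 2. Unitary moduli spaces and their period maps. 3. Unipotent elements. 4. Partial uniformization. 5. Back to the ball.

## 1. Introduction

### 1.1 Some history

Let $E$ be a CM field with maximal real subfield $F$. Let $B$ be a central simple $E$-algebra of degree $d=n+1$ with a positive involution of the second kind, and let $V$ be a free skew-hermitian $B$-module of rank one. Suppose that the $F$-group $G=SU(V)$ is $SU(n,1)$ at one real place and compact at the others. Every arithmetic lattice of $SU(n,1)$ arises from such data, up to commensurability. For a ring $\Lambda$ put
$$\mathbf H^j(\Lambda)=\varinjlim_\Gamma H^j(\Gamma,\Lambda),$$
where $\Gamma$ runs over the congruence subgroups of $G(F)$. This is a smooth representation of $G(\mathbb A_{F,f})$.

When $B$ is a matrix algebra, Kazhdan [Ka] constructed infinite-dimensional representations in $\mathbf H^1(\mathbb C)$ by means of theta series. Ramification of $B$ changes the picture. Following Rapoport and Zink [RZ] and Rogawski [Ro] in dimension two, Clozel [Cl] proved that for sufficiently ramified $B$ the low-degree part of $\mathbf H^*(\mathbb C)$ is spanned by the powers of the Kähler class. In particular the adelic group acts trivially on it. His proof uses automorphic forms and gives no information on torsion.

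**Does the triviality of the action persist with coefficients in $\mathbb F_\ell$?** There are by now many vanishing theorems for torsion classes [LS, EG, CS, Bo, Ks, HL, DHKZ, YZ]. They require a regular coefficient system, or a system of Hecke eigenvalues that is generic to some extent. For instance, Boyer [Bo] shows that an eigensystem occurring in degree $j<n$ has, at the good split places, a chain $\alpha,q\alpha,\dots,q^{n-j}\alpha$ among its Satake parameters. This allows the eigenvalues of Kazhdan's classes already for $j=1$. Trivial actions on torsion cohomology are known in higher rank, for example for $SL_N$ in the stable range [CE]. We know of no such result in the literature for a lattice of real rank one.

### 1.2 The present paper

We give a positive answer under a local hypothesis. Call a non-empty set $S$ of finite places of $F$ *admissible* if:

* its members lie over one odd prime $p_0$, unramified in $E$, and some place over $p_0$ is not in $S$;
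* each $v\in S$ splits in $E$, satisfies $F_v\ne\mathbb Q_{p_0}$, and has $G(F_v)\simeq SL_{m_v}(D_v)$, where $m_v\ge2$ and $D_v$ is a division algebra of degree $e_v=d/m_v$.

For such a set put
$$c(S)=\min\Big(\min_{v\in S}e_v,\ \sum_{v\in S}(m_v-1)\Big).$$

**Theorem A.** *Let $S$ be admissible and let $\ell\ne p_0$ be a prime. Let $w\nmid\ell$ be a finite place of $F$ which belongs to $S$ or at which $B$ is split. Then $G(F_w)$ acts trivially on $\mathbf H^j(\mathbb F_\ell)$ for all $j<c(S)$.*

Here are some comments on the statement.

* The level is arbitrary, also at $\ell$ and $p_0$. The prime $\ell$ need not be large, and no Hecke localization is made. If there are admissible sets over two different primes, every $\ell$ is covered.
* Examples exist for each factorization $n+1=me$ with $m,e\ge2$. Choose $k$ with $k(m-1)\ge e$, and a field $F$ in which $p_0$ is a product of $k+1$ distinct primes of degree two. Let $E$ be its compositum with an imaginary quadratic field split at $p_0$. Take $B=M_m(D)$, where $D$ has invariants $1/e$ and $-1/e$ above each of $k$ of these primes. Then $c(S)=e$. For $m=2$ the range is $j<(n+1)/2$.
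* The conditions on the decomposition of $p_0$ come from the method. We do not treat $w\mid\ell$, nor the algebras that are division algebras at all their ramified places.

Our second result is a topological consequence. Write $\omega(\mathfrak a)$ for the number of prime factors of an ideal $\mathfrak a$.

**Theorem B.** *Let $S$ be admissible, let $j<c(S)$, and let $\Gamma\subset G(F)$ be a torsion-free congruence subgroup. There is a finite set $R$ of primes of $F$ such that the principal congruence subgroups $\Gamma(\mathfrak a)\subset\Gamma$, with $\mathfrak a$ prime to $R$, satisfy the following.*

1. *For each prime $\ell\ne p_0$ there is a constant $\kappa$ such that, for all $\mathfrak a$ prime to $\ell$,*
$$\dim H^j(\Gamma(\mathfrak a),\mathbb F_\ell)\le \kappa\,(1+\omega(\mathfrak a))^{2j}.$$
2. *For a prime $\mathfrak q\notin R$ of residue characteristic $q$, and every $k\ge1$, the map*
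$$H_j(\Gamma(\mathfrak q^k),\mathbb Z[1/p_0q])\to H_j(\Gamma(\mathfrak q),\mathbb Z[1/p_0q])$$
*is an isomorphism.*

The bound in (1) is polynomial in $\log[\Gamma:\Gamma(\mathfrak a)]$.

Let us explain the proof of Theorem A. We keep $V\otimes\mathbb A_f$ fixed and vary the signature. This gives a family of Shimura varieties, including the ball quotient, on which the same adelic group acts. There are three ingredients.

First, a Lefschetz theorem for the Hodge–Tate period map shows that $G(F_v)$ acts trivially on $\mathbf H^j(\mathbb F_\ell)$ for $v\in S$ and $j<e_v$ (Proposition 3.2.2).

Second, at a place $w$ where $B$ is split, this argument gives nothing for the ball. But for a variety having signature $(c,d-c)$ at some real place, with $c\le d/2$, it gives triviality in degrees below $c$. These ranges add up when several places are used at once (Proposition 3.2.4).

Third, certain $p$-adic open subsets of these larger varieties are fibre bundles whose fibre is the tower of ball quotients. A class on the fibre that is invariant under $\prod_{v\in S}G(F_v)$ then produces a class on the larger variety (Proposition 4.1.2). The first ingredient supplies the invariance, and the second controls the resulting class. The degree shifts in the process. To recover the full range we use the third ingredient twice, at two different primes.

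Section 2 collects the geometric input. Sections 3 and 4 prove the three propositions, and Section 5 deduces the theorems.

## 2. Unitary moduli spaces and their period maps

The theorems are trivial if $c(S)=1$. So we assume from now on that $d\ge4$ and that $B$ is not a matrix algebra over $E$. Cohomology has coefficients in $\mathbb F_\ell$ unless stated otherwise.

### 2.1 The moduli spaces

**2.1.1** *Notation.* We regard $V$ as a symplectic $\mathbb Q$-vector space with $\langle bx,y\rangle=\langle x,b^*y\rangle$ for $b\in B$. Let $\mathbf G$ be its $\mathbb Q$-group of $B$-linear similitudes.

The *type* of a $B\otimes_{\mathbb Q}\mathbb C$-module is the function $r$ on $\mathrm{Hom}(E,\mathbb C)$ giving the multiplicity of each simple module. The signature of $V$ determines a type $r_\emptyset$, that of $V^{-1,0}$ for a polarized $B$-linear Hodge structure on $V$. There is an embedding $\sigma_0$ with $r_\emptyset(\sigma_0)=1$, and $r_\emptyset(\sigma)\in\{0,d\}$ for $\sigma\ne\sigma_0,\bar\sigma_0$. By multiplying the form by an element of $F^\times$ we can exchange the values $0$ and $d$ at any chosen real places. This does not change $G$.

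All the types considered below satisfy
$$r(\sigma)+r(\bar\sigma)=d,\qquad r(\sigma_0)=1.$$

**2.1.2** *The towers $Y(r)$.* For a small compact open subgroup $K\subset\mathbf G(\mathbb A_f)$, let $Y(r)_K$ be the complex moduli space of abelian varieties $A$ up to isogeny, equipped with:

* a polarization, up to a rational scalar;
* an action of $B$, compatible with the Rosati involution, such that $\mathrm{Lie}\,A$ has type $r$;
* a $K$-orbit of $B$-linear similitudes from $V\otimes\mathbb A_f$ to the adelic Tate module.

This is a finite, possibly empty, disjoint union of Shimura varieties of Hodge type, attached to groups that agree with $\mathbf G$ over $\mathbb A_f$ [Ko, §8]. It is smooth of dimension $N(r)=\frac12\sum_\sigma r(\sigma)r(\bar\sigma)$.

These abelian varieties have potentially good reduction over every discretely valued field of characteristic zero. Indeed, the rational cocharacter group of a non-trivial toric part would be a non-zero $B$-module. As $B$ is not split, this would force $r(\sigma)\ge2$ for all $\sigma$. So $Y(r)_K$ is proper, and over a $p$-adic field it equals its good reduction locus.

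We write $Y(r)$ for the limit over all $K$. For a small compact subgroup $K'$ we write $Y(r)_{K'}$ for the limit over $K\supset K'$. Put
$$H^j(r)=\varinjlim_K H^j(Y(r)_K).$$
By strong approximation, $G(\mathbb A_{F,f})$ preserves the neutral component of $Y(r_\emptyset)$, which is the tower of congruence ball quotients. Restriction gives an equivariant surjection $H^j(r_\emptyset)\to\mathbf H^j(\mathbb F_\ell)$. It therefore suffices to prove Theorem A for $H^j(r_\emptyset)$.

### 2.2 Period maps

**2.2.1** *Flag varieties and bundles.* Let $p\ne\ell$ be any prime, and choose a field isomorphism $\iota:\mathbb C\simeq C:=\mathbb C_p$. Each embedding $\sigma$ then induces a place of $E$, and of $F$, above $p$. We say that $\sigma$ *lies over* these places. A given $\sigma$ can be made to lie over any given place above $p$ by the choice of $\iota$. Through $\iota$ we view the $Y(r)_K$ as adic spaces over $C$, and their limits as diamonds. The representation $H^j(r)$ does not depend on $p$ or $\iota$.

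Let $\mathrm{Fl}(r)$ be the variety of $B$-stable Lagrangians $x\subset V\otimes C$ of type $r$. By Morita equivalence, $x$ is a family of subspaces $x_\sigma\subset V_\sigma\simeq C^d$ of dimension $r(\sigma)$, with $x_{\bar\sigma}=x_\sigma^\perp$. So $\mathrm{Fl}(r)$ is a product of Grassmannians, one for each real place, and has dimension $N(r)$. The Hodge–Tate filtration defines a $\mathbf G(\mathbb Q_p)$-equivariant map [S1, CS]
$$\pi:Y(r)_{K^p}\to\mathrm{Fl}(r).$$

To $x$ is attached a $\mathbf G$-bundle $\mathcal E_x$ on the Fargues–Fontaine curve. This gives a $\mathbf G(\mathbb Q_p)$-invariant map $\mathrm{BL}:\mathrm{Fl}(r)\to\mathrm{Bun}_{\mathbf G}$. The underlying vector bundle is a sum of components $\mathcal E_{x,\tilde v}$, indexed by the places $\tilde v\mid p$ of $E$. We view $\mathcal E_{x,\tilde v}$ on the curve of the local field $E_{\tilde v}$, which has a point $\infty_\sigma$ of degree one for each $\sigma$ over $\tilde v$. Up to a fixed twist, which we ignore, $\mathcal E_{x,\tilde v}$ is the sheaf of sections of $V_{\tilde v}\otimes\mathcal O$ whose value at each $\infty_\sigma$ lies in the $\sigma$-part of $x$.

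All stacks are taken over $\mathrm{Spd}\,C$. This base change does not affect sheaves on $\mathrm{Bun}_{\mathbf G}$ or on its locally closed substacks [FS, V.2.3]. For a Newton stratum $i_b:\mathrm{Bun}^b_{\mathbf G}\hookrightarrow\mathrm{Bun}_{\mathbf G}$, put $d_b=\langle2\rho,\nu_b\rangle$.

**Fact 2.2.2** (Zhang [Zh]; Daniels, van Hoften, Kim and Zhang [DHKZ, Theorems I and V]). *Consider a Shimura datum of Hodge type, with group $\mathbf G'$ and flag variety $\mathrm{Fl}$.*

1. *The good reduction locus of the Shimura variety, at tame level $K^p$ and infinite level at $p$, is a fibre product $\mathrm{Igs}_{K^p}\times_{\mathrm{Bun}_{\mathbf G'}}\mathrm{Fl}$. The group $\mathbf G'(\mathbb A_f^p)$ acts through the tower of v-stacks $\mathrm{Igs}_{K^p}$, and $\mathbf G'(\mathbb Q_p)$ acts through $\mathrm{Fl}$.*
2. *Suppose that the Shimura variety is proper and $p$ is odd. Let $\mathcal F$ be the derived direct image of $\mathbb F_\ell$ from $\mathrm{Igs}_{K^p}$ to the image of $\mathrm{BL}$, which is an open union of finitely many strata. Then $\mathcal F$ is perverse. In particular $i_b^!\mathcal F$ lies in degrees $\ge d_b$.*

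We apply this to each Shimura variety in $Y(r)$ and take the sum. By base change [S2, 17.6], for every $p\neq\ell$ we have a $\mathbf G(\mathbb Q_p)$-equivariant identification
$$\mathcal K:=R\pi_*\mathbb F_\ell=\mathrm{BL}^*\mathcal F.$$

**Fact 2.2.3.**

1. *An automorphism of a geometric point of $\mathrm{Bun}_{\mathbf G}$ which is the identity on the Harder–Narasimhan graded bundle acts trivially on the cohomology of the stalk of any complex of étale $\mathbb F_\ell$-sheaves* [FS, III.5.1, V.2.2].
2. *For $K_p$ compact open, $[\mathrm{Fl}(r)/K_p]\to\mathrm{Bun}_{\mathbf G}$ is cohomologically smooth* [FS, IV.1.19 and its proof].
3. *For any reductive group, a basic stratum is open, and is the classifying stack of the $p$-adic automorphism group of the corresponding semistable bundle* [FS, III.4.5]. *The semistable locus in a flag variety of minuscule modifications of the trivial bundle is non-empty* [Ra].

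### 2.3 Changing the signature

We need one Igusa stack that serves for all types. Comparisons of this kind go back to Xiao and Zhu [XZ]. They are developed for Igusa stacks by van Hoften and Sempliner [HS]; see also Jiang [Ji]. Our case follows directly from the Siegel case.

**Lemma 2.3.1.** *There is a v-stack $\mathcal I$ over $\mathrm{Bun}_{\mathbf G}$, with an action of $\mathbf G(\mathbb A_f^p)$ and independent of $r$, such that*
$$Y(r)\simeq\mathcal I\times_{\mathrm{Bun}_{\mathbf G}}\mathrm{Fl}(r)$$
*equivariantly for $\mathbf G(\mathbb A_f)$.*

*Proof.* The group $\Delta=\{b\in B:b^*b=1\}$ embeds in $Sp(V)(\mathbb A_f)$. It is Zariski dense in a unitary group, so it spans $B$ over $\mathbb Q$. Its centralizer in $GSp(V)$ is therefore $\mathbf G$.

Let $\mathcal S$ be the good reduction locus of the Siegel variety of $V$, with infinite level at all primes. A geometric point of $\mathcal S$ is fixed by $b\in\Delta$ exactly when $b$ is induced, through the level structure, by a self-quasi-isogeny of the abelian variety. So it is fixed by $\Delta$ exactly when $B$ acts on the abelian variety compatibly with the level structure. Its Hodge–Tate filtration then has the type of the Lie algebra. Hence $Y(r)$ is the part of $\mathcal S^\Delta$ lying over $\mathrm{Fl}(r)$: both are closed subdiamonds of $\mathcal S$, and they have the same geometric points.

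By 2.2.2(1), a point of $\mathcal S$ is a triple $(y,x,\varphi)$. Here $y$ is a point of the Siegel Igusa stack, $x$ is a Lagrangian, and $\varphi$ is an isomorphism from the bundle $\mathcal E(y)$ to $\mathcal E_x$. Passing to equivariant objects commutes with fibre products. So a $\Delta$-fixed point consists of a $\Delta$-equivariant point $y$, a $B$-stable $x$, and a $\Delta$-equivariant $\varphi$.

Let $\mathcal I$ be the stack of $\Delta$-equivariant points $y$ for which $\mathcal E(y)$, with its form and $\Delta$-action, is étale locally similar to $V\otimes\mathcal O$. Such bundles are the same as $\mathbf G$-bundles, and $\mathcal E_x$ is one of them for $x\in\mathrm{Fl}(r)$. The lemma follows. ∎

## 3. Unipotent elements

In this section we bound the degrees in which a unipotent element can act non-trivially. The use of Artin vanishing along $\pi$ comes from [CS]. Schubert stratifications of the flag variety were used, with $p$-torsion coefficients, in [CG+].

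### 3.1 A Lefschetz theorem for cells

Fix $r$, $p$, $\iota$ and $K^p$, and put $N=N(r)$. For a Zariski locally closed subvariety $u:X\hookrightarrow\mathrm{Fl}(r)$ write
$$H^j_c(X,\mathcal K)=H^j(\mathrm{Fl}(r),u_!u^*\mathcal K).$$
We say that $X$ has *depth* $\ge h$ if this vanishes for $j<h$. The Mayer–Vietoris spectral sequence gives:

$(*)$ *If $X$ is the union of $t$ open subsets, and every intersection of one or more of them has depth $\ge h$, then $X$ has depth $\ge h-t+1$.*

For a Lagrangian $L\subset V\otimes\mathbb Q_p$, not necessarily $B$-stable, let $U_L\subset\mathrm{Fl}(r)$ be the set of $x$ transverse to $L\otimes C$. It is an affine open subset, being closed in a big cell of the Lagrangian Grassmannian.

**Lemma 3.1.1.** *Let $U$ be a principal open subset of $U_L$. The common zero locus of $\delta\ge0$ regular functions on $U$ has depth $\ge N-\delta$.*

*Proof.* We use Scholze's theorem [S1, Theorem III.3.18]. In the minimally compactified Siegel variety, the inverse image of the unit polydisc of a standard big cell is affinoid perfectoid. It is pulled back from an affinoid at finite level, and the finite-level functions are dense in its ring. These properties pass to symplectic translates and to rational subsets.

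Translates of the polydisc exhaust the big cell of $L$, and $Y(r)_K$ is finite over a Siegel variety. So $\pi^{-1}(U)$ is an increasing union of inverse images of open affinoids $W\subset Y(r)_K$. Consequently $H_c^j(U,\mathcal K)$ is a filtered colimit of groups $H^j_c(W)$.

Each $W$ is smooth of dimension $N$, and $H^i(W)=0$ for $i>N$ [BM, Theorem 7.3]. Poincaré duality [Hu, §7.5] gives $H_c^j(W)=0$ for $j<N$. This settles $\delta=0$.

In general, the complement of the zero locus is a union of $\delta$ principal open subsets. It has depth $\ge N-\delta+1$ by $(*)$, and the excision sequence concludes. ∎

Let $\lambda$ be a cocharacter of $\mathbf G$ defined over $\mathbb Q_p$, with trivial similitude factor. For a connected component $Z$ of its fixed locus in $\mathrm{Fl}(r)$, consider the *cell*
$$X=\{x:\lim_{t\to0}\lambda(t)x\in Z\}.$$
The cells are smooth, and they are the successive differences of a filtration of $\mathrm{Fl}(r)$ by closed subvarieties. The limit map $\varrho:X\to Z$ is a bundle of affine spaces [BB]. Put $a(X)=\dim X-\dim Z$.

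**Proposition 3.1.2.** *The cell $X$ has depth $\ge a(X)$.*

*Proof.* Let $\Phi\subset Z(C)$ be finite. We first construct an open neighbourhood $Z'$ of $\Phi$ such that $\varrho^{-1}(Z')$ has depth $\ge\dim X$.

Let $V\otimes\mathbb Q_p=\bigoplus V_i$ be the weight decomposition for $\lambda$. The points of $Z$ are graded Lagrangians with a fixed dimension vector. By Zariski density of rational points, there are rational subspaces $L_i\subset V_i$ for $i>0$, and a rational Lagrangian $L_0\subset V_0$, complementary to the corresponding pieces of every point of $\Phi$. Put $L_{-i}=L_i^\perp\subset V_{-i}$ and $L=\bigoplus L_i$. Then $U_L$ is stable under $\lambda$ and contains $\Phi$.

Being open and stable, $U_L$ contains $X_L:=\varrho^{-1}(Z\cap U_L)$. Moreover $X_L$ is closed in $U_L$. Indeed, in an affine $\mathbb G_m$-variety the points having a limit form a closed subvariety, which retracts onto the fixed locus, and $Z\cap U_L$ is closed in the fixed locus.

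Let $\delta=N-\dim X$. Along $Z\cap U_L$, the conormal bundle of $X_L$ is a sum of weight bundles of constant rank. So we can choose homogeneous functions $f_1,\dots,f_\delta$ on $U_L$, vanishing on $X_L$, whose differentials are independent at the points of $\Phi$. The locus $X_{\rm bad}\subset X_L$ where they are dependent is closed and $\lambda$-stable. It is therefore stable under $\varrho$.

Every function on $Z\cap U_L$ extends to an invariant function on $U_L$. Choose an invariant $g$ that vanishes on $X_{\rm bad}\cap Z$ and nowhere on $\Phi$. Put $U=U_L\cap\{g\ne0\}$ and $Z'=Z\cap U$. Then $\varrho^{-1}(Z')=X_L\cap U$ misses $X_{\rm bad}$, so it is open and closed in the zero locus of the $f_i$ in $U$. By Lemma 3.1.1 it has depth $\ge\dim X$.

The same holds for any principal open subset of $Z'$, on multiplying $g$ by another invariant function. For a second Lagrangian $L'$, the set $U_L\cap U_{L'}$ is principal in $U_L$, being defined by a determinant. So the bound holds over every finite intersection of sets of the form $Z'$.

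Finally, $Z$ is covered by $\dim Z+1$ such sets. To see this, choose each new set to meet all irreducible components of the part not yet covered. By $(*)$, $X$ has depth $\ge\dim X-\dim Z$. ∎

**Lemma 3.1.3.** *Let $v\mid p$, let $\tilde v$ be a place of $E$ over $v$, and let $z\in G(F_v)$ fix $X$ pointwise. Suppose that, for every geometric point $x$ of $X$, the endomorphism $z-1$ of $\mathcal E=\mathcal E_{x,\tilde v}$ factors as*
$$\mathcal E\to\mathcal E''\to\mathcal E'\to\mathcal E,$$
*where $\mathcal E''$ is semistable of some slope $s$ and all slopes of $\mathcal E'$ exceed $s$. Then $z$ acts unipotently on each $H^j_c(X,\mathcal K)$.*

*Proof.* The map $z-1$ kills $\mathcal E^{>s}$ and has image in $\mathcal E^{>s}$. So $z$ is the identity on the Harder–Narasimhan graded bundle of $\mathcal E$. If $v$ is split, the same holds on the conjugate component by duality. On the other components $z$ is the identity.

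By 2.2.3(1), $z$ acts trivially on the cohomology sheaves of $\mathcal K|_X$. Now use the spectral sequence $H_c^a(X,\mathcal H^b\mathcal K)\Rightarrow H_c^{a+b}(X,\mathcal K)$. ∎

### 3.2 Two applications

**3.2.1** *A criterion for triviality.* Let $w\nmid\ell$, let $z\ne1$ be a unipotent element of $G(F_w)$, and let $M$ be a smooth $\mathbb F_\ell$-representation of $G(F_w)$. The closure of $z^{\mathbb Z}$ has pro-order prime to $\ell$. So $z$ acts semisimply, and $M=M^z\oplus(z-1)M$ functorially.

The group $G(F_w)$ is isotropic and simply connected, so it has no proper non-central normal subgroup [PR, Theorems 7.1 and 7.6]. Hence, *if $z$ acts unipotently on $M$, then $G(F_w)$ acts trivially.*

**Proposition 3.2.2.** *Let $v\nmid\ell$ be split in $E$, with $G(F_v)\simeq SL_m(D)$, where $m\ge2$ and $D$ is a division algebra of degree $e$. Then $G(F_v)$ acts trivially on $H^j(r_\emptyset)$ for $j<e$.*

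*Proof.* Choose $\iota$ so that $\sigma_0$ lies over a place $\tilde v\mid v$. Then $\mathrm{Fl}(r_\emptyset)=\mathbb P(V_{\sigma_0})$. Let $W\subset V_{\tilde v}$ be a simple $B_{\tilde v}$-submodule, so that $\dim W_{\sigma_0}=e$. Let $\lambda$ have weight $1$ on $W$ and weight $0$ on a complementary submodule.

There are two cells, $\mathbb P(W_{\sigma_0})$ and its complement. The complement has $a=e$. By Proposition 3.1.2, restriction is an injection
$$H^j(Y(r_\emptyset)_{K^p})\hookrightarrow H^j_c(\mathbb P(W_{\sigma_0}),\mathcal K)\qquad(j<e).$$

Let $z=1+\nu$, where $\nu$ is a non-zero $B_{\tilde v}$-linear map $V_{\tilde v}/W\to W$. It fixes $\mathbb P(W_{\sigma_0})$ pointwise. For $x$ in this subspace, let $\mathcal E'$ and $\mathcal E''$ be the subbundle and the quotient of $\mathcal E_{x,\tilde v}$ determined by $W$.

For the other $\sigma$ over $\tilde v$, the space $x_\sigma$ is $0$ or $V_\sigma$. So there is a line bundle $\mathcal L$, of degree $s$ say, with
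$$\mathcal E''=(V_{\tilde v}/W)\otimes\mathcal L,\qquad W\otimes\mathcal L\subsetneq\mathcal E',$$
and the inclusion has torsion cokernel. All slopes of $\mathcal E'$ are therefore $\ge s$.

Suppose that the last Harder–Narasimhan quotient $\mathcal Q$ of $\mathcal E'$ had slope $s$. The generically surjective $B_{\tilde v}$-linear map $W\otimes\mathcal L\to\mathcal Q$ is then a map between semistable bundles of the same slope. So it is surjective, with kernel $W'\otimes\mathcal L$ for a proper submodule $W'$. As $W$ is simple, $W'=0$. Then $\mathcal E'=\mathcal Q=W\otimes\mathcal L$, which is false.

Thus Lemma 3.1.3 applies, and $z$ acts unipotently on $H^j(Y(r_\emptyset)_{K^p})$ for $j<e$. We conclude by 3.2.1 and pass to the limit over $K^p$. ∎

**3.2.3** *Transvections.* Let $w\nmid\ell$ be a place at which $B$ is split, and let $\tilde w$ be a place of $E$ above it. Then $G(F_w)$ is $SL_d(F_w)$, or the special unitary group of an isotropic hermitian space. Fix a transvection $z_w\in G(F_w)$.

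The image $W$ and the kernel $H$ of $z_w-1$ on $V_{\tilde w}$ satisfy $W\subset H$. Under Morita equivalence they are a line and a hyperplane. Let $\lambda_w$ be the coroot attached to $z_w$. It has weights $1,0,-1$ on $W$, $H/W$, $V_{\tilde w}/H$.

For a finite set $T$ of such places put
$$\theta_T=\prod_{w\in T}(z_w-1).$$
By 3.2.1, $\theta_T$ acts semisimply on smooth representations of the compact group generated by the $z_w$, and $M\mapsto\theta_TM$ is an exact functor on them.

**Proposition 3.2.4.** *Let $1\le c\le d/2$, and let $T$ be a set of places above $p$ at which $B$ is split. Suppose that, for some $\iota$, over each $w\in T$ lies an embedding $\sigma$ with $r(\sigma)\in\{c,d-c\}$. Then*
$$\theta_TH^j(r)=0\qquad\text{for } j<c\,|T|.$$

*Proof.* We use the cells of $\lambda=\prod_{w\in T}\lambda_w$. They are stable under all the $z_w$. Each is a product of cells in the Grassmannian factors, and $a$ is additive.

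Consider the factor attached to an embedding $\sigma$ over $\tilde w$, with $w\in T$. Put $\alpha_\sigma=1$ if $W_\sigma\subset x_\sigma$, and $\alpha_\sigma=0$ otherwise. Put $\beta_\sigma=1$ if $x_\sigma\subset H_\sigma$, and $\beta_\sigma=0$ otherwise. The cells of this factor are the non-empty level sets of $(\alpha_\sigma,\beta_\sigma)$. Counting the tangent directions of positive weight gives:

| $(\alpha_\sigma,\beta_\sigma)$ | $(1,1)$ | $(0,1)$ | $(1,0)$ | $(0,0)$ |
|---|---|---|---|---|
| $a$ | $0$ | $r(\sigma)$ | $d-r(\sigma)$ | $d-1$ |

If $w$ is not split in $E$, then $\sigma$ and $\bar\sigma$ both lie over $\tilde w$ and describe the same factor, with $(\alpha_{\bar\sigma},\beta_{\bar\sigma})=(\beta_\sigma,\alpha_\sigma)$.

Let $X$ be a cell with $a(X)<c|T|$. For some $w\in T$, the factors over $w$ contribute less than $c$ to $a(X)$. By the table, no $\sigma$ over $\tilde w$ has the value $(0,0)$. Those with $r(\sigma)\in\{c,d-c\}$ have the value $(1,1)$, and there is at least one of them.

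The first property shows that $z_w$ fixes $X$ pointwise. For $x\in X$, let $\mathcal E'$ be the subbundle of $\mathcal E_{x,\tilde w}$ determined by $W$, and $\mathcal E''$ the quotient determined by $V_{\tilde w}/H$. Then $z_w-1$ factors through a map $\mathcal E''\to\mathcal E'$. Both bundles are sums of copies of a line bundle. Their slopes are
$$\mu(\mathcal E')=-\sum_{\sigma}(1-\alpha_\sigma),\qquad\mu(\mathcal E'')=-\sum_\sigma\beta_\sigma,$$
where $\sigma$ runs over the embeddings over $\tilde w$. The difference $\sum_\sigma(\alpha_\sigma+\beta_\sigma-1)$ is positive. By Lemma 3.1.3, $z_w-1$ is nilpotent on $H_c^j(X,\mathcal K)$, and so is $\theta_T$.

The other cells have no cohomology in degrees $j<c|T|$, by Proposition 3.1.2. By excision, $\theta_T$ is nilpotent on $H^j(Y(r)_{K^p})$ in these degrees. Being semisimple, it is zero. ∎

## 4. Partial uniformization

We now transfer information from the varieties of higher rank to $Y(r_\emptyset)$. The set $S$ of this section need not be admissible.

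### 4.1 The statement

**4.1.1** *Data.* Fix an odd prime $p\ne\ell$, an isomorphism $\iota$, and an integer $1\le c\le d/2$. Let $S$ be a non-empty set of places of $F$ above $p$, split in $E$, such that $\sigma_0$ lies over none of them. Write $G(F_v)\simeq SL_{m_v}(D_v)$ with $D_v$ a division algebra.

For each $v\in S$, suppose given two embeddings $\sigma_v,\sigma'_v$ lying over the same place $\tilde v\mid v$ of $E$, with
$$r_\emptyset(\sigma_v)=0,\qquad r_\emptyset(\sigma'_v)=d.$$
For $I\subset S$, define the type $r_I$ by
$$r_I(\sigma_v)=c,\qquad r_I(\sigma_v')=d-c\qquad(v\in I),$$
and by $r_I=r_\emptyset$ at all other real places. The sum of $r_I$ over the embeddings lying over $\tilde v$ is a multiple of $d$, independent of $I$.

Finally, let $T$ be a set of places above one prime $q\ne p,\ell$, at which $B$ is split. Put $\theta=\theta_T$.

**Proposition 4.1.2.** *Assume that $c\le\sum_{v\in S}(m_v-1)$, and that*
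$$\theta H^i(r_I)=0\qquad\text{for }\ \emptyset\ne I\subset S\ \text{ and }\ i<c+|I|-1.$$
*Let $j<c$ be such that $\theta H^i(r_\emptyset)=0$ for all $i<j$. Then $\theta H^j(r_\emptyset)$ has no non-zero vector fixed by $\prod_{v\in S}G(F_v)$.*

The rest of the section is devoted to the proof.

### 4.2 The semistable loci

**4.2.1** *Levels.* Put $J_v=\mathrm{Aut}_{B_{\tilde v}}(V_{\tilde v})$. Then $\prod_{v\in S}J_v$ is a direct factor of $\mathbf G(\mathbb Q_p)$, and $G(F_v)$ is the kernel of the reduced norm on $J_v$. There is a corresponding factorization of $\mathrm{Bun}_{\mathbf G}$.

We use small levels $K$ that have a direct factor $K_v\subset J_v$ for each $v\in S$, and a pro-$q$ direct factor $K_q\subset\mathbf G(\mathbb Q_q)$ normalized by the $z_w$, $w\in T$. Such levels are cofinal. For $P\subset S$ write $J_P=\prod_{v\in P}J_v$ and $K=K^PK_P$, with $K_P=\prod_{v\in P}K_v$.

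Take invariants under $K_q$, and apply the Hochschild–Serre spectral sequence to the remaining factor of $K^P$, which commutes with the $z_w$. Since $\theta$ is exact, we obtain:

$(**)$ *If $\theta H^i(r)=0$ for $i<h$, then $\theta H^i(Y(r)_{K^P})=0$ for $i<h$, and $\theta H^h(Y(r)_{K^P})=(\theta H^h(r))^{K^P}$.*

Put $Y=Y(r_S)_K$. Let $O_v\subset Y$ be the open subset where the $\tilde v$-component of the bundle is semistable. Put
$$O=\bigcup_{v\in S}O_v,\qquad O_P=\bigcap_{v\in P}O_v.$$

**Lemma 4.2.2.** *The restriction $H^i(Y)\to H^i(O)$ is surjective for $i+1<\sum_{v\in S}m_v$.*

*Proof.* We first bound $d_b$ on the strata met by $Y\smallsetminus O$. On the curve of $E_{\tilde v}$ we have $B_{\tilde v}\otimes\mathcal O\simeq\mathcal End(\mathcal P)$, where $\mathcal P$ is semistable of rank $d$ and $\gcd(d,\deg\mathcal P)=m_v$. By Morita equivalence $\mathcal E_{x,\tilde v}=\mathcal P\otimes\mathcal V_x$. Here $\mathcal V_x\subset\mathcal P^\vee$ is a subsheaf of colength $d-r_S(\sigma)$ at each $\infty_\sigma$. The total colength is a multiple of $d$, so $m_v$ divides $\deg\mathcal V_x$.

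Let $s_1\ge\dots\ge s_d$ be the slopes of $\mathcal V_x$. The place $v$ contributes $\sum_{a<a'}(s_a-s_{a'})$ to $d_b$. If $s_t>s_{t+1}$, this is at least
$$\sum_{a\le t<a'}(s_a-s_{a'})=d\,(s_1+\dots+s_t)-t\deg\mathcal V_x.$$
The sum $s_1+\dots+s_t$ is the degree of a subbundle, so the right side is a positive multiple of $m_v$. Hence $d_b\ge\sum_v m_v$ on all these strata.

Let $u$ be the inclusion of their complement in the image of $\mathrm{BL}$. The fibre of $\mathcal F\to Ru_*u^*\mathcal F$ is a finite extension of complexes $Ri_{b*}i_b^!\mathcal F$. By 2.2.2(2), it lies in degrees $\ge\sum m_v$. By 2.2.3(2), $Ru_*$ commutes with pullback to $[\mathrm{Fl}(r_S)/K_p]$. Taking global sections there, we find that the fibre of $R\Gamma(Y)\to R\Gamma(O)$ lies in degrees $\ge\sum m_v$. ∎

**4.2.3** *The local torsors.* Let $\mathrm{Fl}_v$ be the product of the two Grassmannian factors of $\mathrm{Fl}(r_S)$ attached to $\sigma_v$ and $\sigma'_v$. Let $\Omega_v\subset\mathrm{Fl}_v$ be the locus where $\mathcal E_{x,\tilde v}$ is semistable.

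For the type $r_\emptyset$, the $\tilde v$-component is a fixed bundle $\mathcal E^0_v=V_{\tilde v}\otimes\mathcal L$, with $\mathcal L$ a line bundle. It is semistable, its group of $B$-linear automorphisms is $J_v$, and it has the same degree as $\mathcal E_{x,\tilde v}$.

By 2.2.3(3), $\Omega_v$ is open and non-empty, and the $B$-linear isomorphisms $\mathcal E_{x,\tilde v}\simeq\mathcal E_v^0$ form a $J_v$-torsor $\mathcal M_v\to\Omega_v$. This torsor is equivariant for the action of $K_v$ on $\Omega_v$. Write $\mathcal M_P\to\Omega_P$ for the product over $v\in P$. A smooth representation $A$ of $J_P$ defines a sheaf
$$\widetilde A=\mathcal M_P\times^{J_P}A\quad\text{on }[\Omega_P/K_P].$$

The next lemma is the Hochschild–Serre spectral sequence of $p$-adic uniformization, as used in [SS] and [Da, §5.2], with a Shimura variety in place of the finite set of double cosets.

**Lemma 4.2.4.** *Let $\emptyset\ne P\subset S$ and $I=S\smallsetminus P$. There is a first quadrant spectral sequence, equivariant for the $z_w$ with $w\in T$,*
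$$E_2^{a,i}=H^a\big([\Omega_P/K_P],\widetilde{A^i}\,\big)\Rightarrow H^{a+i}(O_P),\qquad A^i=H^i(Y(r_I)_{K^P}).$$

*Proof.* We have $\mathrm{Fl}(r_S)=\mathrm{Fl}(r_I)\times\prod_{v\in P}\mathrm{Fl}_v$. On $\mathrm{Fl}(r_I)\times\mathcal M_P$, the tautological isomorphisms identify the $\mathbf G$-bundle pulled back from $\mathrm{Fl}(r_S)$ with the one pulled back from $\mathrm{Fl}(r_I)$. Lemma 2.3.1 therefore gives
$$Y(r_S)\times_{\prod_{v\in P}\mathrm{Fl}_v}\mathcal M_P\ \simeq\ Y(r_I)\times\mathcal M_P.$$

Changing the trivialization by $g\in J_P$ composes the isomorphism $\varphi$ in the fibre product with $g$. This is the Hecke action of $g$ on $Y(r_I)$, since $g$ fixes $\mathrm{Fl}(r_I)$ pointwise. So $O_P\to[\Omega_P/K_P]$ is the pullback of
$$[Y(r_I)_{K^P}/J_P]\to[\mathrm{Spd}\,C/J_P]$$
along the map classifying $\mathcal M_P$. The displayed map is quasi-compact and quasi-separated. By base change [S2, 17.6], the higher direct images of $\mathbb F_\ell$ on $[\Omega_P/K_P]$ are the sheaves $\widetilde{A^i}$. Take the Leray spectral sequence. ∎

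### 4.3 Proof of Proposition 4.1.2

Suppose that $\xi\in\theta H^j(r_\emptyset)$ is non-zero and fixed by $\prod_{v\in S}G(F_v)$. Choose $K$ as in 4.2.1, fixing $\xi$. Put $k=|S|$.

*Step 1: $\theta H^j(O_S)\ne0$.* By $(**)$, $\xi$ belongs to $A:=\theta H^j(Y(r_\emptyset)_{K^S})$, and the corresponding groups in lower degrees vanish. Lemma 4.2.4 gives
$$\theta H^j(O_S)=H^0([\Omega_S/K_S],\widetilde A).$$
On the subrepresentation $A'\subset A$ generated by $\xi$, the group $J_S$ acts through the reduced norms.

The pushout of $\mathcal M_v$ by the reduced norm is the torsor of isomorphisms from $\det\mathcal V_x$ to a fixed line bundle. Now
$$\det\mathcal V_x=(\det\mathcal P^\vee)\Big(-\sum_\sigma(d-r_S(\sigma))\,\infty_\sigma\Big)$$
does not depend on $x$, and $K_v$ acts on it through the reduced norm. So this pushout is a trivial torsor on $\Omega_v$. Hence $\widetilde{A'}$ pulls back to the constant sheaf $A'$ on $\Omega_S$, with $K_S$ acting through its reduced norms. These fix $\xi$. Since $\Omega_S$ is non-empty, $\xi$ defines a non-zero section of $\widetilde{A'}\subset\widetilde A$.

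*Step 2: $\theta H^{j+k-1}(O)\ne0$.* Apply $\theta$ to the Čech spectral sequence
$$E_1^{a,i}=\bigoplus_{|P|=a+1}H^i(O_P)\Rightarrow H^{a+i}(O).$$
The term $\theta E_1^{k-1,j}=\theta H^j(O_S)$ lies in the last column, so no differential leaves it.

For $1\le t\le k-1$, the differential $d_t$ arriving there starts from a subquotient of $\bigoplus_{|P|=k-t}\theta H^{j+t-1}(O_P)$. For such $P$, the set $I=S\smallsetminus P$ has $t$ elements, and $j+t-1<c+t-1$. So this group is zero by the hypothesis, $(**)$ and Lemma 4.2.4. The term therefore survives.

*Step 3.* We have $j+k<c+k\le\sum_vm_v$. By Lemma 4.2.2 and Step 2, $\theta H^{j+k-1}(Y)\ne0$. But $j+k-1<c+k-1$, so this contradicts $(**)$ and the hypothesis for $I=S$. ∎

## 5. Back to the ball

### 5.1 Proof of Theorem A

Let $S$ be admissible and $c=c(S)$. Since $m_v\ge2$, we have $c\le d/2$. The case $w\in S$ is Proposition 3.2.2. So fix a place $w\nmid\ell$ at which $B$ is split.

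**5.1.1** *Choice of embeddings.* Choose $\iota_0:\mathbb C\simeq\mathbb C_{p_0}$ such that $\sigma_0$ lies over a place outside $S$. For $v\in S$, choose two distinct embeddings $\sigma_v,\sigma'_v$ over a place $\tilde v\mid v$. They exist because $F_v\ne\mathbb Q_{p_0}$, and they are not complex conjugate because $v$ is split. Rescale the form on $V$ so that $r_\emptyset(\sigma_v)=0$ and $r_\emptyset(\sigma_v')=d$. We are now in the situation of 4.1.1, and the types $r_I$ are fixed for the rest of the proof.

The prime $p_0$ is unramified in the Galois closure of $E$ in $\mathbb C$. So $\iota_0$ determines a Frobenius element, whose orbits on $\mathrm{Hom}(E,\mathbb C)$ are the places of $E$ above $p_0$. By Chebotarev's theorem, infinitely many primes $q$ admit an isomorphism $\iota_1:\mathbb C\simeq\mathbb C_q$ with the same Frobenius element. Choose such a $q$ that is odd, different from $p_0$ and $\ell$, prime to $w$, and such that $B$ is split above $q$.

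For $\iota_1$, the embeddings $\sigma_v$ and $\sigma_v'$ lie over one place of $E$. Let $u_v$ be the place of $F$ below it. The $u_v$ are distinct and split in $E$, and $\sigma_0$ lies over none of them. Put $T=\{u_v:v\in S\}$.

**5.1.2** *First transfer, at $p_0$.* We claim that
$$\theta_TH^j(r_\emptyset)=0\qquad(j<c).\tag{1}$$
For $\emptyset\ne I\subset S$, apply Proposition 3.2.4 with $\iota_1$ and the set $\{u_v:v\in I\}$. It shows that $\theta_T$ kills $H^i(r_I)$ for $i<c|I|$, and $c|I|\ge c+|I|-1$. So Proposition 4.1.2 applies to $(\iota_0,S,T)$.

If (1) failed, the first non-zero group would contain no non-zero vector fixed by $\prod_{v\in S}G(F_v)$. But $c\le e_v$ for all $v\in S$, so by Proposition 3.2.2 all its vectors are fixed. This proves (1).

**5.1.3** *Second transfer, at $q$.* Suppose that $M:=(z_w-1)H^j(r_\emptyset)$ is non-zero for some $j<c$, and take $j$ minimal.

Fix $v\in S$. Choose an isomorphism $\iota$, at the residue characteristic of $w$, for which $\sigma_v$ lies over $w$. Proposition 3.2.4 gives
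$$(z_w-1)H^i(r_{\{v\}})=0\qquad(i<c).$$
Now apply Proposition 4.1.2 to $(\iota_1,\{u_v\},\{w\})$, with the embeddings $\sigma_v,\sigma_v'$. Here $G(F_{u_v})=SL_d(F_{u_v})$, so the numerical hypothesis reads $c\le d-1$, which holds. The only auxiliary type is $r_{\{v\}}$. We conclude that $M$ has no non-zero vector fixed by $G(F_{u_v})$.

By 3.2.1, $z_{u_v}-1$ is therefore non-zero on every non-zero $G(F_{u_v})$-stable subspace of $M$. The groups $G(F_u)$, $u\in T$, preserve $M$ and commute with one another. Applying the operators $z_u-1$ one after the other, we obtain $\theta_TM\ne0$. This contradicts (1).

So $z_w$ acts trivially on $H^j(r_\emptyset)$ for $j<c$, and by 3.2.1 so does $G(F_w)$. ∎

### 5.2 Proof of Theorem B

Choose $R$ so that, outside $R$, the algebra $B$ is split and $G$ has a reductive model $\mathcal G$. Enlarge $R$ so that the adelic closure of $\Gamma$ has the form $K_R\times\prod_{w\notin R}\mathcal G(\mathcal O_w)$. Then $\Gamma(\mathfrak a)$ is the kernel of the map from $\Gamma$ to $Q=\mathcal G(\mathcal O_F/\mathfrak a)$. This map is surjective by strong approximation.

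**5.2.1** *The covering group acts trivially.* Let $\ell\ne p_0$ be prime to $\mathfrak a$. Let $K'$ be the part of the closure of $\Gamma$ away from $\mathfrak a$. The space
$$M^i=\varinjlim_kH^i(\Gamma(\mathfrak a^k))$$
is a smooth representation of $\prod_{w\mid\mathfrak a}G(F_w)$. It is the abutment of the equivariant Hochschild–Serre spectral sequence with terms $H^a(K',\mathbf H^{i-a}(\mathbb F_\ell))$.

For $i<c(S)$, Theorem A shows that each $z_w$ with $w\mid\mathfrak a$ acts unipotently on $M^i$. So the whole product acts trivially, by 3.2.1. The groups $\Gamma(\mathfrak a)/\Gamma(\mathfrak a^k)$ have order prime to $\ell$. It follows that
$$H^i(\Gamma(\mathfrak a^k))=M^i\qquad(k\ge1,\ i<c(S)),\tag{2}$$
and that $Q$ acts trivially on $H^i(\Gamma(\mathfrak a))$.

**5.2.2** *Proof of part (1).* Each factor $\mathcal G(\mathcal O_F/\mathfrak q^k)$ of $Q$ has the same mod $\ell$ cohomology as $\mathcal G(\mathcal O_F/\mathfrak q)$. A Sylow $\ell$-subgroup of the latter is monomial in $GL_d$ over the algebraic closure of the residue field. So it is an extension of a subgroup of $\mathfrak S_d$ by an abelian group of rank at most $d$. Its Betti numbers are therefore bounded in each degree, independently of $\mathfrak q$.

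Put $\omega=\omega(\mathfrak a)$. The Künneth formula gives $\dim H^t(Q)=O((1+\omega)^t)$.

Let $h_i=\dim H^i(\Gamma(\mathfrak a))$. By 5.2.1, the spectral sequence of $\Gamma(\mathfrak a)\subset\Gamma$ has $E_2^{t,i}=H^t(Q)\otimes H^i(\Gamma(\mathfrak a))$ for $i<c(S)$. Following the differentials that leave $E_2^{0,j}$, we get
$$h_j\le\dim H^j(\Gamma)+\sum_{t=2}^{j+1}\dim H^t(Q)\cdot h_{j+1-t}.$$
We have $h_0=1$, and $t+2(j+1-t)\le2j$ for $t\ge2$. By induction, $h_j=O((1+\omega)^{2j})$.

**5.2.3** *Proof of part (2).* By transfer, the map on homology with coefficients in $\mathbb Z[1/p_0q]$ is split surjective. Its kernel is finitely generated. For each $\ell\nmid p_0q$, the kernel reduced modulo $\ell$ injects into the kernel of
$$H_j(\Gamma(\mathfrak q^k),\mathbb F_\ell)\to H_j(\Gamma(\mathfrak q),\mathbb F_\ell),$$
by the universal coefficient theorem. The latter kernel is zero by equation (2). So the former is zero as well. ∎
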